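# Parabolic equations with measurable coefficients above a moving graph: a characterization of $L^p$ solvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=\partial_t-\operatorname{div}(A\nabla)$, where $A(x,t)$ is real, bounded, measurable, uniformly elliptic and independent of the transverse variable $\lambda$. No symmetry is assumed. Let $\Omega=\{\lambda>\varphi(x,t)\}$, where $\varphi$ is Lip$(1,1/2)$. We prove that the $L^p$ Dirichlet problem for $L$ in $\Omega$ is solvable for some $p\in(1,\infty)$ if and only if $D_t^{1/2}\varphi\in\mathrm{BMO}$. The same condition characterizes solvability of the regularity problem. For these two problems and real equations, this settles the question on time-dependent domains raised by Auscher, Egert and Nyström.

## 1. Introduction

Let $n\ge1$. Write $z=(x,t)\in\mathbb R^n\times\mathbb R$, $X=(\lambda,z)$, $\nabla=(\partial_\lambda,\nabla_x)$ and $\|z\|=\max(|x_1|,\dots,|x_n|,|t|^{1/2})$. We consider
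$$L=\partial_t-\operatorname{div}(A(z)\nabla),\qquad L^*=-\partial_t-\operatorname{div}(A^T(z)\nabla),\qquad \Omega=\{\lambda>\varphi(z)\}.$$
Here $A$ is a real measurable $(n+1)\times(n+1)$ matrix, and
$$A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A|\le\Lambda,\qquad |\varphi(z)-\varphi(z')|\le\Lambda\|z-z'\|.\tag{1.1}$$
A Lip$(1,1/2)$ function $\varphi$ is *regular* if $D_t^{1/2}\varphi$ belongs to parabolic BMO. Equivalently, its graph is parabolic uniformly rectifiable [HLN].

Auscher, Egert and Nyström [AEN] developed a theory of such operators in the half-space and proved the parabolic Kato square root estimate. The first open problem in their introduction is to treat the domains $\Omega$. The difficulty is that flattening the boundary creates the drift $(\partial_t\varphi)\partial_\lambda$, whose coefficient is only a distribution. Smoother changes of variables destroy the independence of $\lambda$.

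### The result

Put $\delta(X)=\lambda-\varphi(z)$ and $X(s,z)=(\varphi(z)+s,z)$. Let $\mathcal C(X)$ be the parabolic cylinder centered at $X$ of radius $\delta(X)/(100(\Lambda+1))$. A *cube* is a set $Q=Q(z_Q,\rho_Q)=\{\|z-z_Q\|<\rho_Q\}$.

We identify $\partial\Omega$ with $\mathbb R^{n+1}$ and write $\omega^X$ for the parabolic measure of $L$. Set
$$P_Q=X\big(\rho_Q,\,z_Q+(0,100\rho_Q^2)\big),\qquad \omega_Q=\omega^{P_Q},$$
$$\|f\|_{1,p}=\|\nabla_xf\|_p+\|D_t^{1/2}f\|_p,\qquad \widetilde N(F)(z)=\sup_{s>0}\Big(\operatorname{avg}_{\mathcal C(X(s,z))}|F|^2\Big)^{1/2}.$$

**Theorem 1.** *Assume (1.1). The following are equivalent.*

**(a)** *$\varphi$ is regular.*

**(b)** *For every bounded weak solution of $Lu=0$ in $\Omega$ and every cube $Q$,*
$$\int_{\{z\in Q,\ 0<\delta<\rho_Q\}}|\nabla u|^2\,\delta\,dX\le C\|u\|_\infty^2|Q|.$$

**(c)** *Parabolic measure is $A_\infty$: there is $\sigma>0$ such that $\omega_Q(E)\le C(|E|/|Q|)^\sigma$ for all cubes $Q$ and Borel sets $E\subset Q$. Equivalently, the $L^p$ Dirichlet problem is solvable for some $p<\infty$.*

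**(d)** *The $L^p$ regularity problem is solvable for some $p\in(1,\infty)$: for all $f\in C_c^\infty(\mathbb R^{n+1})$, the solution $u(X)=\int f\,d\omega^X$ satisfies $\|\widetilde N(\nabla u)\|_p\le C\|f\|_{1,p}$.*

*The constants in each statement depend only on $n$, $\Lambda$ and the constants in any other. When the statements hold, (d) holds for all $p$ in an interval $(1,p_0)$.*

In particular, solvability for one operator in this class implies solvability for all of them and for their adjoints.

### Best previous results

* **Measurable coefficients, stationary boundary.** The elliptic versions of (c) and (d) are due to Hofmann, Kenig, Mayboroda and Pipher [HKMP1, HKMP2]. For time-independent $\varphi$, (c) is due to Auscher, Egert and Nyström [AEN2]. In the same setting (d) is due to Dindoš, Pipher and Ulmer [DPU], who explain that their method does not reach moving boundaries.
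* **Constant coefficients, moving boundary.** For the heat equation, (c) can fail [KW], and Lewis and Murray [LM] proved (a)⇒(c). Bortz, Hofmann, Martell and Nyström [BHMN] proved (c)⇒(a). The regularity problem was treated in [HL1, HL2, N2].
* **Locally smooth coefficients, moving boundary.** Under Carleson conditions on the derivatives of $A$, (a)⇒(c) is in [HL3, RN]. Bortz, Ferris, Hidalgo-Palencia and Hofmann [BFHH] proved the converse under an $L^1$ Carleson condition. For nonsymmetric $A$ they assume solvability for both $L$ and $L^*$.
* **Duality.** Regularity implies the adjoint Dirichlet problem [DD]. Dindoš [D] proved a converse on regular graphs, assuming that the regularity problem is already solvable for some exponent.

Theorem 1 allows measurable coefficients and a moving boundary at the same time, and it proves both sufficiency and necessity of (a). The exponent cannot be prescribed, even for symmetric $A$ in a half-space [N3]. The corresponding assertion for the Neumann problem is false already for elliptic operators [Mo]. We do not treat complex coefficients or systems.

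### Method

As in [HKMP1, AEN2], we use resolvents of the tangential operator to build a height function adapted to $L$. We keep its scale $r$ as an independent variable, so no change of variables is made and $\varphi$ is never differentiated in time. A single identity, (3.3), then gives the main estimate for both (b) and (d).

For (c)⇒(a) we adapt the use of level sets from [BHMN], with the quotient $u/\partial_\lambda u$ in place of the Green function $u$. We first prove the required square function estimate with respect to the parabolic measure about which nothing is assumed. We then transfer it to Lebesgue measure by applying (a)⇒(c) in an auxiliary regular domain.

Let (c\*) and (d\*) denote the statements for $L^*$. Reversing time and transposing $A$ exchanges $L$ and $L^*$ and preserves (a). It therefore suffices to prove
$$\text{(a)}\Rightarrow\text{(b)}\Rightarrow\text{(c)},\qquad (\mathrm c^*)\Rightarrow\text{(a)},\qquad \text{(a)}\Rightarrow(\mathrm d^*)\Rightarrow\text{(c)}.$$

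## 2. Background

### 2.1 Conventions

Dyadic subcubes are obtained by repeatedly splitting a cube into $2^{n+2}$ half-open cubes of half the radius. We write $M$ for the uncentered maximal operator over cubes, and $d\mu=dz\,dr/r$. At a given scale $r$, put
$$\langle F\rangle_p(z)=\big(\operatorname{avg}_{Q(z,r)}|F|^p\big)^{1/p},\qquad 1\le p\le\infty.$$
We often use that $\int|F|\,dz=\int\langle F\rangle_1\,dz$.

A function $F(r,z)=F_r(z)$ is *Carleson* if $\int_0^{\rho_Q}\int_Q|F|^2d\mu\le C|Q|$ for all $Q$. Let $\mathcal P_r$ be convolution with $r^{-n-2}e^{-c\|z\|/r}$, where $c>0$ may be decreased finitely many times. If $F$ is Carleson, then so are $(\mathcal P_rF_r^2)^{1/2}$ and $\mathcal P_r|F_r|$.

We apply differential operators only to locally bounded functions $v$ with $\nabla v\in L^2_{\rm loc}$ and $\partial_tv=\operatorname{div}U+h$, where $U\in L^2_{\rm loc}$ and $h\in L^1_{\rm loc}$. The product and chain rules hold in this class, and its compactly supported members are admissible test functions. To see this, mollify in all variables: $v$ converges boundedly a.e., while $\nabla v$, $U$ and $h$ converge in norm. Thus, with $\Gamma(u,v)=(A+A^T)\nabla u\cdot\nabla v$,
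$$L(uv)=uLv+vLu-\Gamma(u,v),\qquad L\Phi(v)=\Phi'(v)Lv-\Phi''(v)A\nabla v\cdot\nabla v.$$
The same formulas hold for $L^*$.

### 2.2 Potential theory

We use the maximum principle and the usual interior estimates: Caccioppoli, Poincaré, local boundedness with any positive exponent, Hölder continuity and Harnack's inequality. Since $A$ is independent of $\lambda$, the $\lambda$-derivative of a solution is again a solution.

Let $G$ be the Green function of $\Omega$ and let $G_Q=G(P_Q,\cdot)$. The following standard estimates hold under (1.1) alone, for some $\beta>0$. See [FSY, N1], and [HL3, BFHH, D] for nonsymmetric coefficients.

* **(B1)** $\omega_Q(Q)\approx1$, and $\omega_Q(2J)\lesssim\omega_Q(J)$ for cubes $J\subset4Q$.
* **(B2)** $1-\omega^{X(s,z)}(Q(z,\rho))\lesssim(s/\rho)^\beta$. Also $\omega^{X(s,z)}(Q(z,\rho))\ge c_K$ if $s\le K\rho$.
* **(B3)** For $z\in2Q$ and $0<s\le r\le\rho_Q$,
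$$G_Q(X(s,z))\approx s\,\frac{\omega_Q(Q(z,s))}{|Q(z,s)|},\qquad G_Q(X(s,z))\lesssim(s/r)^\beta G_Q(X(r,z)).$$
* **(B4)** Suppose $L^*U=0$ and $|U|\le1$ in $\{z\in3Q,\ 0<\delta<2\rho_Q\}$, and $U$ vanishes continuously at $\delta=0$. Then $|U|\lesssim\rho_Q^{n+1}G_Q$ in $\{z\in Q,\ 0<\delta<\rho_Q\}$.
* **(B5)** $\omega_Q(E)\approx\omega_Q(J)\,\omega_J(E)$ for cubes $J\subset Q$ and $E\subset J$.

The time-reversed statements hold for $L^*$.

By (B1), (B5) and [CF], the $A_\infty$ condition is equivalent to each of the following, uniformly in $Q$:

* for some $p_0>1$, $\big(\operatorname{avg}_Q(d\omega_Q/dz)^{p_0}\big)^{1/p_0}\lesssim|Q|^{-1}$, with $\omega_Q$ absolutely continuous on $Q$;
* for every $\varepsilon>0$ there is $\eta>0$ such that $E\subset Q$ and $\omega_Q(E)<\eta\,\omega_Q(Q)$ imply $|E|<\varepsilon|Q|$.

Its equivalence with solvability of the Dirichlet problem for some $p$ is also standard [N1, BFHH].

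### 2.3 Resolvents

For $\xi\in\mathbb R^{1+n}$, let $\xi_\parallel$ denote its last $n$ entries. Let $A_\parallel$ be the lower right $n\times n$ block of $A$. Fix $k=n+2$ and put
$$H=\partial_t-\operatorname{div}_x(A_\parallel\nabla_x),\qquad R_r=(1+r^2H)^{-1},\qquad T_r=rHR_r^k=r^{-1}(R_r^{k-1}-R_r^k).$$
For $v=R_r(h+r\operatorname{div}_xF)$ we have
$$\langle v\rangle_2^2+\langle r\nabla v\rangle_2^2\lesssim\mathcal P_r(h^2+|F|^2),\tag{2.1}$$
$$|v(z)|\lesssim\operatorname*{ess\,sup}_{z'}\,e^{-c\|z-z'\|/r}(|h|+|F|)(z').\tag{2.2}$$
Estimate (2.1) follows by testing the equation with $v$ times a smooth exponential weight. Local boundedness then gives (2.2). These estimates define $R_r$ on data of polynomial growth, and $R_r1=1$.

The kernel of $R_r^j$ is the fundamental solution of $H$ multiplied by $r^{-2j}\tau^{j-1}e^{-\tau/r^2}/(j-1)!$, where $\tau$ is the time difference. Aronson's Gaussian bound [Ar] therefore gives
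$$|R_r^jh|\lesssim_j\mathcal P_r|h|\qquad(j\ge k-1).\tag{2.3}$$

We use the parabolic Kato theorem of [AEN]: *$H$ is maximal accretive on $L^2(\mathbb R^{n+1})$, the domain of $\sqrt H$ is $\{f\in L^2:\|f\|_{1,2}<\infty\}$, and $\|\sqrt Hf\|_2\approx\|f\|_{1,2}$.* Together with the quadratic estimates for injective maximal accretive operators [Mc], it gives, for $j\ge1$ and $f,F\in L^2$,
$$\int|rHR_r^jf|^2d\mu\approx\|f\|_{1,2}^2,\qquad\int|rR_r^j\operatorname{div}_xF|^2d\mu\lesssim\|F\|_2^2.\tag{2.4}$$
In the first estimate, finiteness of the left side implies finiteness of the right side, as one sees by applying it to $R_\varepsilon f$. The second follows by duality from the Kato estimate for $H^*$.

Let $\chi_Q$ be a standard cutoff equal to $1$ on $2Q$ and supported in $3Q$. By Strichartz's characterization [St, DDH], a Lip$(1,1/2)$ function $\psi$ is regular if and only if
$$\int_Q\int_{|s-t|<\rho_Q^2}\frac{|\psi(x,t)-\psi(x,s)|^2}{|t-s|^2}\,ds\,dz\lesssim|Q|\quad\text{for all }Q.$$
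By the difference formula for the $H^{1/2}$ seminorm, this is equivalent to
$$\|\chi_Q(\psi-\psi(z_Q))\|_{1,2}^2\lesssim|Q|\quad\text{for all }Q.\tag{2.5}$$

**Lemma 2.** *Let $\psi$ be Lip$(1,1/2)$.*

1. *If $F\in L^\infty$ and $j\ge1$, then $rR_r^j\operatorname{div}_xF$ is bounded and Carleson.*
2. *If $\psi$ is regular, then $(R_r\psi-\psi)/r$ is bounded and Carleson.*
3. *If $T_r\psi$ is Carleson, then $\psi$ is regular.*

*Proof.* Boundedness follows from (2.2), after subtracting a constant in part 2. Fix $Q$ of radius $\rho$, and assume $\psi(z_Q)=0$.

For parts 1 and 2, apply (2.4) to $\chi_QF$ and $\chi_Q\psi$. By (2.2), the remaining data contribute $O(r/\rho)$ on $Q$ for $r<\rho$.

For part 3, let $f=\chi_Q\psi$. Since $T_r1=0$, (2.3) gives
$$T_rf=\chi_QT_r\psi+\psi T_r\chi_Q+O(r/\rho).$$
Here the error is the integral of the kernel against $(\chi_Q(z')-\chi_Q(z))(\psi(z')-\psi(z))$. On $4Q$ we have $|\psi|\lesssim\rho$, and $\|\chi_Q\|_{1,2}^2\lesssim\rho^{-2}|Q|$. Hence $\int_0^\rho\int_{4Q}|T_rf|^2d\mu\lesssim|Q|$.

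For $r<\rho$, the $L^2$ norm of $T_rf$ outside $4Q$ is at most $Cr^{-1}e^{-c\rho/r}\|f\|_2$. For $r\ge\rho$, we have $\|T_rf\|_2\le2\|f\|_2/r$. Thus $\int|T_rf|^2d\mu\lesssim|Q|$, and (2.4) gives (2.5). ∎

## 3. Adapted heights and the key estimate

In this section $\varphi$ is regular, and constants may depend on $\|D_t^{1/2}\varphi\|_{\rm BMO}$.

### 3.1 Adapted heights

Let $e_0$ be the unit vector in the $\lambda$-direction and let $B=(Ae_0)_\parallel$, so that $L\lambda=-\operatorname{div}_xB$. Define
$$\gamma_r=\frac{R_r\varphi-\varphi}{r}-rR_r\operatorname{div}_xB,\qquad \Psi_r=\varphi+r(1+R_r+\dots+R_r^{k-1})\gamma_r.$$
Since $\varphi+r\gamma_r=R_r(\varphi-r^2\operatorname{div}_xB)$ and $r^2HR_r=1-R_r$, a telescoping sum gives
$$L(\lambda-\Psi_r)=r^{-1}R_r^{k-1}\gamma_r.$$

Subtracting the resolvent equations at two scales gives $r\gamma_r-s\gamma_s=(r^2/s^2-1)\,sR_r\gamma_s$. Hence $\partial_r(r\gamma_r)=2R_r\gamma_r$. Using also $\partial_rR_r=-2r^{-1}R_r(1-R_r)$ and telescoping again, we get
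$$\partial_r\Psi_r=2kR_r^k\gamma_r.$$
By (2.1) and (2.2), this derivative exists in $L^\infty$, and that of the gradient exists in $L^2_{\rm loc}$.

Define $\gamma_r^*$ and $\Psi_r^*$ in the same way for $L^*$. Suppressing $r$, put
$$w=\lambda-\Psi^*,\qquad \tilde w=\lambda-\Psi,\qquad e=w-\tilde w,\qquad \theta=-\partial_rw,$$
$$q=A\nabla w\cdot\nabla w,\qquad F=rL^*w,\qquad \tilde F=rL\tilde w.$$
The functions $\nabla w,\nabla\tilde w,e,\theta,q,F,\tilde F$ do not depend on $\lambda$. By Lemma 2,
$$b=\big(\mathcal P_r(\gamma_r^2+\gamma_r^{*2})\big)^{1/2}$$
is bounded and Carleson.

For a function $\vartheta(z)$, write
$$[\![\vartheta]\!]=\langle\vartheta\rangle_\infty+\langle r\nabla\vartheta\rangle_2+\langle r^2H^*\vartheta\rangle_\infty.$$
Estimates (2.1)–(2.3) give
$$|w-\delta|+|\tilde w-\delta|\le C_0r,\qquad\langle\nabla w\rangle_2+\langle\nabla\tilde w\rangle_2\lesssim1,\tag{3.1}$$
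$$\langle e/r\rangle_2+\langle F\rangle_\infty+\langle\tilde F\rangle_\infty+[\![\theta]\!]\lesssim b.\tag{3.2}$$

Let $Y=(A^T\nabla w+A\nabla\tilde w)_\parallel$. Adding the equations for $w$ and $\tilde w$ gives
$$-\partial_te=\operatorname{div}_xY+(F+\tilde F)/r.$$
Also $-\partial_t\vartheta=\operatorname{div}_x(A_\parallel^T\nabla_x\vartheta)+H^*\vartheta$, and $Y\cdot\nabla_x\vartheta+A\nabla e\cdot\nabla\vartheta=\Gamma(w,\vartheta)$. The product rule for $e\vartheta$ now yields our main identity:
$$\Gamma(w,\vartheta)=\partial_t(e\vartheta)+\operatorname{div}_x\big(\vartheta Y+eA_\parallel^T\nabla_x\vartheta\big)+\vartheta\,\frac{F+\tilde F}{r}+eH^*\vartheta.\tag{3.3}$$

### 3.2 Vertical averages

We consider functions $u$ on $\Omega$ such that
$$|u|\le1,\qquad Lu=m,\qquad|m|\le\delta^{-2}\sum_j1_{\mathcal C(X(s_j,z_j))},\tag{3.4}$$
where the cubes $Q(z_j,s_j)$ form a finite disjoint family. The case $m=0$ suffices for (b). Sources are needed in Section 6.

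Let $N=100(\Lambda+C_0)$ and
$$W(r,z)=\{X(s,z'):z'\in Q(z,2r),\ r<s<10Nr\}.$$
Let $\Sigma$ be the set of $(r,z)$ for which $W(r,z)$ meets $\operatorname{supp}m$. On $\Sigma$ we have $r\approx s_j$ and $\|z-z_j\|\lesssim s_j$ for some $j$. By disjointness, $1_\Sigma$ is Carleson.

Put $a=1$ on $\Sigma$, and $a=r(\operatorname{avg}_W|\nabla u|^2)^{1/2}$ elsewhere. By Caccioppoli's inequality,
$$r(\operatorname{avg}_W|\nabla u|^2)^{1/2}\lesssim a\lesssim1\quad\text{everywhere}.$$

Let $V$ be $u$ or $u^2$. In either case $\operatorname{avg}_W|LV|\lesssim a/r^2$. For a fixed $\kappa\in C_c^\infty(N,5N)$, define
$$M_\kappa(r,z)=\frac1r\int V(\lambda,z)\,\kappa(w/r)\,d\lambda.$$

**Lemma 3.** *We have $|M_\kappa|\lesssim1$ and $\langle M_{\kappa'}\rangle_\infty+\langle r\nabla M_\kappa\rangle_2\lesssim a$. Moreover, $\partial_tM_\kappa=\operatorname{div}_xU+h$ with $\langle rU\rangle_2+\langle r^2h\rangle_1\lesssim a$.*

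*Proof.* The first bound is clear, and it gives the bound for $M_{\kappa'}$ on $\Sigma$. Off $\Sigma$, write $M_{\kappa'}=-\int\kappa(w/r)\,\partial_\lambda V\,d\lambda$ and use local boundedness for the solution $\partial_\lambda u$.

The gradient bound follows from (3.1) and
$$r\nabla_xM_\kappa=\int\kappa\,\nabla_xV\,d\lambda+M_{\kappa'}\nabla_xw.$$

Finally, the equations for $V$ and $w$ give
$$r\partial_tM_\kappa=\operatorname{div}_x\!\int\kappa\,(A\nabla V)_\parallel\,d\lambda+\int\Big(\kappa LV-\frac{\kappa'}rA\nabla V\cdot\nabla w\Big)d\lambda-M_{\kappa'}\Big(\operatorname{div}_x(A^T\nabla w)_\parallel+\frac Fr\Big).$$
In the last term, move $M_{\kappa'}$ inside the divergence. This produces the term $\nabla_xM_{\kappa'}\cdot(A^T\nabla w)_\parallel$. Every term then has the stated size, by (3.1), (3.2) and the bounds already proved. ∎

**Lemma 4.** *Fix $r$. Let $\chi\in C_c^\infty(\mathbb R^{n+1})$ satisfy $|\chi|+r|\nabla\chi|+r^2|\partial_t\chi|\lesssim1$. Let $\iota(z)=0$ if $\chi$ is constant on $Q(z,r)$, and $\iota(z)=1$ otherwise. Then*
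$$r\Big|\int\chi M_\kappa\,\Gamma(w,\vartheta)\,dz\Big|\lesssim\int_{\operatorname{dist}(z,\operatorname{supp}\chi)\le r}(a+b+\iota)\,[\![\vartheta]\!]\,dz.$$

*Proof.* Let $\zeta=\chi M_\kappa$. By Lemma 3, $\partial_t\zeta=\operatorname{div}_xU'+h'$ with
$$\langle r\nabla\zeta\rangle_2+\langle rU'\rangle_2+\langle r^2h'\rangle_1\lesssim a+\iota.$$
By (3.3), the integral to be estimated equals
$$\int\Big[U'\cdot\nabla_x(e\vartheta)-h'e\vartheta-\nabla_x\zeta\cdot(\vartheta Y+eA_\parallel^T\nabla_x\vartheta)+\zeta\vartheta\frac{F+\tilde F}r+\zeta eH^*\vartheta\Big]dz.$$
By (3.1),
$$\langle\nabla(e\vartheta)\rangle_2+\langle e\vartheta/r\rangle_\infty+\langle\vartheta Y+eA_\parallel^T\nabla_x\vartheta\rangle_2\lesssim[\![\vartheta]\!].$$
So the first three terms have local $L^1$ averages at most $C(a+\iota)[\![\vartheta]\!]/r$. By (3.2), the last two have local $L^1$ averages at most $Cb[\![\vartheta]\!]/r$. ∎

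## 4. The Dirichlet problem

### 4.1 Proof of (a)⇒(b)

By Fubini's theorem, (b) is the case $m=0$ of the following statement.

**Proposition 5.** *If $\varphi$ is regular and $u$ satisfies (3.4), then $a$ is Carleson, with a constant independent of $u$ and $m$.*

*Proof.* Fix $Q$ of radius $\rho$ and $0<\varepsilon<\rho$. For $K\ge1$ let
$$Z_K=\{(r,z):\varepsilon/K<r<K\rho,\ \operatorname{dist}(z,Q)<Kr\}.$$
Now take $K=10N$. Let $\mathcal B$ be the part of $Z_K$ where $r\le K\varepsilon$, or $r\ge\rho/K$, or $\operatorname{dist}(z,\partial Q)<Kr$. Then $\mu(\mathcal B)\lesssim|Q|$, uniformly in $\varepsilon$.

Choose a smooth $\chi(r,z)\in[0,1]$, equal to $1$ on $(\varepsilon,\rho)\times Q$ and supported in $Z_2$, with $r|\partial_r\chi|+r|\nabla\chi|+r^2|\partial_t\chi|\lesssim1$. Choose $0\le\Phi\in C_c^\infty(N,5N)$ equal to $1$ on $[2N,4N]$. Put
$$I=2\int_0^\infty\!\!\int_\Omega\chi\,\Phi(w/r)\,A\nabla u\cdot\nabla u\,dX\,dr.$$
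If $z\in Q$ and $4N\varepsilon<\delta<\rho$, then (3.1) gives $\int\chi\Phi(w/r)\,dr\gtrsim\delta$. Since $a\lesssim1$ on $\mathcal B\cup\Sigma$, it follows that
$$\int_{Z_K}a^2d\mu\lesssim I+|Q|.\tag{4.1}$$

Take $V=u^2$, so that $LV=2um-2A\nabla u\cdot\nabla u$. Test this equation with $\chi\Phi(w/r)$, use $L^*\Phi(w/r)=r^{-2}(F\Phi'-q\Phi'')$, and integrate in $r$. The terms containing $m$ or a derivative of $\chi$ are bounded by $C\mu(Z_K\cap(\Sigma\cup\mathcal B))\lesssim|Q|$. Therefore
$$I=\int\chi\,(qM_{\Phi''}-FM_{\Phi'})\,d\mu+O(|Q|).$$

Let $\kappa(y)=\Phi'(y)/y$. Direct differentiation gives
$$M_{\Phi''}=-r\partial_rM_\kappa-\theta M_{\kappa'},\qquad\partial_rq=-\Gamma(w,\theta).$$
Integrating by parts in $r$, we obtain
$$I=-\int\chi\big(rM_\kappa\Gamma(w,\theta)+q\theta M_{\kappa'}+FM_{\Phi'}\big)d\mu+O(|Q|).$$
Apply Lemma 4 to the first term. Apply Lemma 3, (3.2) and $\langle q\rangle_1\lesssim1$ to the other two. This gives
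$$I\lesssim|Q|+\int_{Z_K}(ab+b^2)\,d\mu.$$
The left side of (4.1) is finite, so Young's inequality and the Carleson property of $b$ give $\int_{Z_K}a^2d\mu\lesssim|Q|$. Let $\varepsilon\to0$. ∎

### 4.2 Proof of (b)⇒(c)

This is the argument of [KKPT, DPP], which we include for the present domains.

Let $\omega=\omega_Q$, and let $E\subset Q$ satisfy $\omega(E)<\eta\,\omega(Q)$. We may assume that $E$ is relatively open. Fix a large $K$, and let $j_0$ be the largest integer with $\eta K^{j_0}<1$.

For $1\le j\le j_0$, let $\mathcal F_j$ be the family of maximal dyadic subcubes $J$ with $\omega(E\cap J)>\eta K^j\omega(J)$. Let $O_j$ be their union. The sets $O_j$ decrease and contain $E$. By maximality and doubling,
$$\omega(O_{j+1}\cap J)\le(C/K)\,\omega(J)\qquad(J\in\mathcal F_j,\ j<j_0).\tag{4.2}$$
In particular, the families $\mathcal F_j$ are disjoint when $K$ is large.

For each such $J$, choose distinct children $J'$ and $J''$. Put
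$$S=\bigcup_{j<j_0}\ \bigcup_{J\in\mathcal F_j}(J'\setminus O_{j+1}),\qquad u(X)=\omega^X(S).$$
If $J\in\mathcal F_j$, then $1_S=1_{J'}$ on $J\setminus O_{j+1}$. Let $X'=X(\tau\rho_J,z_{J'})$ and $X''=X(\tau\rho_J,z_{J''})$. By Harnack's inequality, (B5) and (4.2), the set $O_{j+1}\cap J$ has parabolic measure at most $C_\tau/K$ from either point. Hence (B2) gives
$$u(X')-u(X'')\ge1-C\tau^\beta-C_\tau/K\ge\tfrac12,$$
once we choose $\tau$ small and then $K$ large.

Join $X'$ to $X''$ by boundedly many interior cylinders. Poincaré's inequality and local boundedness yield
$$\int_{\{z\in J,\ \tau\rho_J/2<\delta<2\tau\rho_J\}}|\nabla u|^2\delta\,dX\gtrsim|J|.$$
These regions have bounded overlap. So (b) implies
$$(j_0-1)|E|\le\sum_{j<j_0}|O_j|\lesssim|Q|.$$
Since $j_0\to\infty$ as $\eta\to0$, (c) follows. ∎

## 5. The converse: (c\*)⇒(a)

Assume (1.1) and (c\*). Nothing is assumed about the parabolic measure of $L$.

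### 5.1 A monotone solution

**Lemma 6.** *There are a doubling measure $\nu\in A_\infty(dz)$ and a positive solution of $Lu=0$ in $\Omega$ such that $g=\partial_\lambda u$ satisfies*
$$g(X(s,z))\approx\frac{u(X(s,z))}s\approx\frac{\nu(Q(z,s))}{|Q(z,s)|}.\tag{5.1}$$

*Proof.* Let $Q_j=Q(0,2^j)$. Divide the adjoint objects $\omega^*_{Q_j}$ and $G^*_{Q_j}$ by $\omega^*_{Q_j}(Q_0)$. By (B1), (B3), (B5) and (c\*), a subsequence converges to a doubling $A_\infty$ measure $\nu$ and a solution $u$. They satisfy the second comparison in (5.1), and
$$u(X(s,z))\lesssim(s/r)^\beta u(X(r,z))\qquad(s\le r).\tag{5.2}$$
Thus $u$ vanishes on $\partial\Omega$ and has polynomial growth. Interior estimates and doubling give $|g|\lesssim u/\delta$.

We next show that $g\ge0$. Fix $h,\varepsilon>0$ and let
$$v=\big(u-(1+\varepsilon)u(\cdot+he_0)\big)_+.$$
This function vanishes near $\partial\Omega$. Since $|\partial_\lambda\log u|\lesssim1/\delta$, it also vanishes where $\delta\ge s_0$, for some $s_0$. Extended by zero, it is a subsolution in all of space-time.

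The support of $v$ occupies a fraction $O(1/K)$ of any cylinder of radius $Ks_0$. For large $K$, local boundedness therefore shows that the value of $v$ at the center is at most half of its supremum on that cylinder. If $v\not\equiv0$, iteration forces exponential growth, which is impossible. So $v=0$, and letting $\varepsilon\to0$ gives $g\ge0$.

For the lower bound, let $z^-=z-(0,s^2)$. By (5.2) and the mean value theorem, there is $s'\in(cs,s)$ with $g(X(s',z^-))\gtrsim u(X(s,z^-))/s$. Harnack's inequality for $g$ and the doubling of $\nu$ give $g(X(s,z))\gtrsim u(X(s,z))/s$. ∎

Put $\ell=\log g$ and $D=u/g$. Then $D\approx\delta$. Since $Lg=L(gD)=0$,
$$LD=\Gamma(\ell,D),\qquad D_\lambda=1-D\ell_\lambda,\tag{5.3}$$
where the subscript denotes $\partial_\lambda$.

Fix $N_1\ge4$ so that $r\le D\le2r$ implies $2r/N_1<\delta<N_1r/2$. Define
$$\alpha(r,z)=r\Big(\operatorname{avg}_{\{z'\in Q(z,2r),\ r/N_1<\delta<N_1r\}}|\nabla\ell|^2\Big)^{1/2}.$$
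Let $W'=\{z'\in Q(z,r),\ 2r/N_1<\delta<N_1r/2\}$. Interior estimates for the solutions $u$, $g$ and $g_\lambda$, together with (5.1), give
$$\operatorname{avg}_{W'}|\nabla D|^2\lesssim1,\qquad r\sup_{W'}|\ell_\lambda|+r^2\big(\operatorname{avg}_{W'}|\nabla\ell_\lambda|^2\big)^{1/2}\lesssim\alpha(r,z)\lesssim1.\tag{5.4}$$

### 5.2 From $\alpha$ to regularity

**Lemma 7.** *Let $d\ge0$ be $1$-Lipschitz for $\|\cdot\|$, and let $\psi$ be Lip$(1,1/2)$ with $|\psi-\varphi|\lesssim d$. Assume either that $d\equiv0$, or that $d>0$ and $|\partial_t\psi|\lesssim1/d$. If $\tilde\alpha=\alpha1_{\{r>d(z)\}}$ is Carleson, then $\psi$ is regular.*

*Proof.* **Averaged level sets.** Let $\Theta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
$$h_r(z)=\varphi(z)+\int_{\varphi(z)}^\infty\Theta(D/r)\,d\lambda,\qquad E_r=\int L\big(\Theta(D/r)\big)\,d\lambda.$$
Extend $\Theta(D/r)$ by $1$ below the graph. Locally in $z$, we can then write $h_r=\lambda_0+\int_{\lambda_0}^\infty\Theta(D/r)\,d\lambda$ with a constant $\lambda_0$. It follows that $\langle\nabla h_r\rangle_2\lesssim1$. Since $\int\partial_\lambda[\Theta(D/r)]\,d\lambda=-1$, it also follows that
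$$Hh_r+\operatorname{div}_xB=E_r,\qquad\text{where }B=(Ae_0)_\parallel.\tag{5.5}$$

By (5.3),
$$L\Theta(D/r)=r^{-1}\Theta'\,\Gamma(\ell,D)-r^{-2}\Theta''A\nabla D\cdot\nabla D.$$
In the last term, insert $1=D_\lambda+D\ell_\lambda$ and integrate the part containing $D_\lambda$ by parts. We get
$$E_r=\frac1r\int\Big[\Theta'\,\Gamma(\ell+D_\lambda,D)-\Theta''\,\frac Dr\,\ell_\lambda\,A\nabla D\cdot\nabla D\Big]d\lambda.$$
As $\nabla D_\lambda=-\ell_\lambda\nabla D-D\nabla\ell_\lambda$, estimate (5.4) gives
$$\langle rE_r\rangle_1\lesssim\alpha\lesssim\tilde\alpha+d/r.\tag{5.6}$$

The same insertion in $\partial_rh_r=-r^{-2}\int\Theta'(D/r)D\,d\lambda$ gives $\partial_rh_r=c_0+O(\alpha)$, where $c_0=\int_0^\infty\Theta$. Since $|h_s-\varphi|\lesssim s$, integration from $\min(d,r)$ to $r$ yields
$$|\psi-h_r+c_0r|\lesssim d+\int_0^r\tilde\alpha_s\,ds.\tag{5.7}$$

By Lemma 2(3), it suffices to show that $T_r\psi$ is Carleson. Let $\pi_r=\min(d/r,r/d)$. This function is Carleson, because $\int_0^\infty\pi_r^2\,dr/r\le1$.

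**The region $r>d(z)$.** Testing (5.5) with $R_r^{*k}\xi$ for $\xi\in C_c^\infty$ gives
$$T_r\psi=T_r(\psi-h_r+c_0r)+rR_r^kE_r-rR_r^k\operatorname{div}_xB.$$
These test functions are admissible because they and their local energies decay exponentially.

If $r>d(z)$, then $d(z')/r\le(1+\|z-z'\|/r)^2\pi_r(z')$ for all $z'$. So (2.3), (5.6) and (5.7) give, at such $(r,z)$,
$$|T_r\psi|\lesssim\mathcal P_r\Big(\pi_r+\tilde\alpha_r+\frac1r\int_0^r\tilde\alpha_s\,ds\Big)+|rR_r^k\operatorname{div}_xB|.$$
The right side is Carleson by Hardy's inequality and Lemma 2(1).

**The region $r\le d(z)$.** Use a standard cutoff to write $\psi-\psi(z)=f_1+f_2$. Here $f_1$ is supported in $Q(z,d(z)/2)$, and $f_2$ vanishes on $Q(z,d(z)/4)$. Then $|\partial_tf_1|\lesssim1/d(z)$, so
$$T_rf_1+rR_r^k\operatorname{div}_x(A_\parallel\nabla_xf_1)=rR_r^k\partial_tf_1=O(r/d(z)).$$
For $f_2$, each of the two terms on the left is $O(r/d(z))$ at $z$, by (2.2). Hence, in this region,
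$$|T_r\psi|\lesssim\pi_r+|rR_r^k\operatorname{div}_x(A_\parallel\nabla_x\psi)|.$$
This is Carleson by Lemma 2(1). ∎

By Lemma 7 with $d=0$, it remains to prove that $\alpha$ is Carleson.

### 5.3 The Carleson estimate for $\alpha$

For a cube $J$, put
$$W_J=\Big\{z\in4J,\ \frac{\rho_J}{2N_1}<\delta<N_1\rho_J\Big\},\qquad\alpha_J^2=\rho_J^2\operatorname{avg}_{W_J}|\nabla\ell|^2,\qquad g_J=\frac{\nu(J)}{|J|}.$$
Then $g\approx g_J$ on $W_J$, and
$$\alpha(r,z)\lesssim\alpha_J\lesssim1\qquad(z\in2J,\ \rho_J/2<r\le\rho_J).\tag{5.8}$$
A *tree* with top $Q$ is a family of dyadic subcubes of $Q$ that contains $Q$ and contains all dyadic ancestors, within $Q$, of its members.

**Lemma 8.** *If $\mathcal T$ is a tree with top $Q$, and $g_J\le Kg_{J'}$ for all $J,J'\in\mathcal T$, then $\sum_{J\in\mathcal T}\alpha_J^2|J|\le C_K|Q|$.*

*Proof.* We may assume that $\mathcal T$ is finite.

**Step 1: an estimate with respect to $\omega_Q$.** The function $v=g/(g+g_Q)$ satisfies $0<v<1$ and
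$$Lv=2g_Q(g+g_Q)^{-3}A\nabla g\cdot\nabla g\ge0.$$
By the maximum principle, $v$ dominates the Green potential of every bounded, compactly supported function between $0$ and $Lv$. Hence $\int G_Q\,Lv\le1$.

For $J\in\mathcal T$ we have $Lv\ge c_K|\nabla\ell|^2$ on $W_J$. If also $N_1\rho_J\le\rho_Q$, then (B1) and (B3) give $G_Q\gtrsim\rho_J\omega_Q(J)/|J|$ on $W_J$. The regions $W_J$ have bounded overlap, and the boundedly many remaining generations are covered by $\alpha_J\lesssim1$. Thus
$$\sum_{J\in\mathcal T}\alpha_J^2\,\omega_Q(J)\le C_K.$$
By Chebyshev's inequality, there is $C_1=C_1(K)$ such that
$$E=\Big\{z\in Q:\sum_{J\in\mathcal T}\alpha_J^21_J(z)\le C_1\Big\}\quad\text{satisfies}\quad\omega_Q(E)\ge\tfrac12\omega_Q(Q).$$

Let $\mathcal T'=\{J\in\mathcal T:J\cap E\ne\emptyset\}$, which is again a tree with top $Q$. Considering the smallest cube of $\mathcal T'$ that contains a given point, we see that
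$$\sum_{J\in\mathcal T'}\alpha_J^21_J\le C_1\quad\text{everywhere}.\tag{5.9}$$
Moreover, $E$ is a finite disjoint union of dyadic cubes $J_i$ whose parents belong to $\mathcal T'$.

**Step 2: a larger regular domain.** Put
$$d(z)=\min_{J\in\mathcal T'}\big(\rho_J+\operatorname{dist}(z,J)\big).$$
This function is positive and $1$-Lipschitz, and $d\le2\rho_{J_i}$ on $J_i$.

If $d(z)<r\le\rho_Q$, then passing to an ancestor gives $J\in\mathcal T'$ with $z\in2J$ and $\rho_J/2<r\le\rho_J$. If $r>\max(d(z),\rho_Q)$, then $z\in Q(z_Q,2r)$. Hence (5.8) and (5.9) give, for every cube $Q'$,
$$\int_0^{\rho_{Q'}}\!\!\int_{Q'}\alpha^21_{\{r>d\}}\,d\mu\lesssim|Q'|+\sum_{J\in\mathcal T',\,J\subset10Q'}\alpha_J^2|J|\lesssim(1+C_1)|Q'|.$$

Take a smooth Whitney partition of unity $\{\eta_j\}$ with bounded overlap, where $\eta_j$ is supported in $Q(z_j,d(z_j)/2)$ and $d|\nabla\eta_j|+d^2|\partial_t\eta_j|\lesssim1$. Set
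$$\psi=\sum_j\eta_j\big(\varphi(z_j)-(\Lambda+2)d(z_j)\big).$$
Then
$$\varphi-Cd\le\psi\le\varphi-d,\qquad|\nabla\psi|\lesssim1,\qquad|\partial_t\psi|\lesssim1/d.$$
It follows that $\psi$ is Lip$(1,1/2)$: use the derivative bounds at distances below $d/2$, and the first bound at larger distances.

By Lemma 7, $\psi$ is regular, with constants depending only on $n,\Lambda,K$. By Section 4, the parabolic measure $\omega'$ of $L$ in $\Omega'=\{\lambda>\psi\}\supset\overline\Omega$ satisfies (c).

**Step 3: the set $E$ is large.** Let $U(X)=\omega'^X(E)$. If $z\in\frac12J_i$, the point $X(0,z)\in\partial\Omega$ lies at height at most $C\rho_{J_i}$ above $\partial\Omega'$. So (B2) in $\Omega'$ gives $U(X(0,z))\gtrsim1$. The maximum principle in $\Omega$ and (B1) imply
$$U(P_Q)\gtrsim\sum_i\omega_Q(\tfrac12J_i)\gtrsim\omega_Q(E)\gtrsim1.$$
On the other hand, $P_Q$ lies at height comparable to $\rho_Q$ above $\partial\Omega'$. Harnack's inequality and (c) in $\Omega'$ give
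$$U(P_Q)\lesssim\omega'_{2Q}(E)\le C_K(|E|/|Q|)^{\sigma_K}.$$
Therefore $|E|\ge c_K|Q|$.

**Step 4: iteration.** Let
$$\mathfrak m=\max_{J_0\in\mathcal T}\ \frac1{|J_0|}\sum_{J\in\mathcal T,\,J\subset J_0}\alpha_J^2|J|<\infty.$$
Apply Steps 1–3 to the subtree whose top $J_0$ attains the maximum. By (5.9), the cubes that meet $E$ contribute at most $C_1|J_0|$. The maximal remaining cubes are disjoint and lie in $J_0\setminus E$. Thus $\mathfrak m\le C_1+(1-c_K)\mathfrak m$, which proves the lemma. ∎

Since $\nu\in A_\infty$, there is $K$ with the following property. For every cube $Q$, the maximal dyadic subcubes $J$ with $g_J/g_Q\notin[K^{-1/2},K^{1/2}]$ cover at most half of $Q$. The cubes not contained in any of these form a tree to which Lemma 8 applies. Repeating inside the stopping cubes gives
$$\sum_{J\subset Q\ \mathrm{dyadic}}\alpha_J^2|J|\le2C_K|Q|.$$
By (5.8), $\alpha$ is Carleson. Lemma 7 now proves (a). ∎

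## 6. The regularity problem

Let $U_f$ denote the bounded solution of $L^*U_f=0$ with boundary values $f$.

In Sections 6.1–6.3 we assume (a), and hence (c). We also assume that $A$ is smooth with bounded derivatives; no constant will depend on this smoothness. To remove the assumption, mollify $A$. By (B2) and interior estimates, the solutions converge locally uniformly, and their gradients converge weakly in $L^2_{\rm loc}$. Fatou's lemma then preserves (d\*).

Like [HKMP2, DPU], we argue by duality. Here Lemma 4 and Proposition 5 supply the estimates for the dual solution.

### 6.1 Function spaces

Let $\phi\in C_c^\infty(Q(0,1))$ have nonzero integral. Choose a Schwartz function $\tilde\phi$, with Fourier transform compactly supported away from $0$, such that $f=\int_0^\infty\phi_r*\tilde\phi_r*f\,dr/r$. Here subscripts denote $L^1$-normalized parabolic dilates. For $f\in C_c^\infty$, put
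$$Sf=\Big(\int_0^\infty\langle r^{-1}\tilde\phi_r*f\rangle_2^2\,\frac{dr}r\Big)^{1/2}.$$
We write $f^\sharp$ for any nonnegative function such that
$$|f(z)-f(z')|\le\|z-z'\|\,(f^\sharp(z)+f^\sharp(z')).$$

We need two standard facts from parabolic Littlewood–Paley theory. First, for a suitable choice of $f^\sharp$,
$$\|Sf\|_p+\|f^\sharp\|_p\lesssim\|f\|_{1,p}\qquad(1<p<\infty).\tag{6.1}$$
One may take $f^\sharp=CM(|\nabla_xf|+\sup_j2^j|\Delta_jf|)$, where the $\Delta_j$ are parabolic Littlewood–Paley projections.

Second, $f=\sum c_if_i$ in $L^{(n+2)/(n+1)}$, where $\sum|c_i|\lesssim\|Sf\|_1$ and each $f_i$ is supported in a cube $J_i$, with
$$\|f_i\|_{1,2}\le|J_i|^{-1/2},\qquad\|f_i\|_1\lesssim\rho_{J_i}.$$
This follows by inserting the tent space atomic decomposition [CMS, Ru] of $r^{-1}\tilde\phi_r*f$ into the reproducing formula.

Put $b_f=\mathcal P_r|T_r^*f|$. For every bounded Carleson function $\mathfrak a\ge0$,
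$$\int\mathfrak a\,b_f\,d\mu\lesssim\|Sf\|_1.\tag{6.2}$$
It suffices to check this for one atom, supported in a cube $J$ of radius $\rho$. On $(0,\rho)\times2J$, use Cauchy–Schwarz and (2.4). On the complement, use $b_f\lesssim r^{-1}\mathcal P_r|f|$. This bounds the remaining integral by $C\|f\|_1\int_0^\infty e^{-c\rho/r}r^{-2}dr\lesssim1$.

We also need to localize. Let $Q$ have radius $\rho$, and let $\chi$ be a standard cutoff equal to $1$ on $4Q$ and supported in $5Q$. Put $f_0=f-\operatorname{avg}_{5Q}f$ and $f^Q=\chi f_0$. We claim that
$$\|Sf^Q\|_1+\|(f^Q)^\sharp\|_1\lesssim\int_{10Q}(Sf+Mf^\sharp)\,dz.\tag{6.3}$$

Indeed, $\int_{10Q}|f_0|\lesssim\rho\int_{10Q}f^\sharp$, and we may take $(f^Q)^\sharp=(f^\sharp+C|f_0|/\rho)1_{5Q}$. For $z\in10Q$ and $r<\rho$, expand the product around $z$ as in Lemma 2(3). Since $|\tilde\phi_r*\chi|\lesssim r^2/\rho^2$, we get for a.e. such $z$
$$\langle\tilde\phi_r*f^Q\rangle_2\lesssim\langle\tilde\phi_r*f\rangle_2+\frac{r^2}{\rho^2}|f_0|+\frac{r^2}\rho Mf^\sharp.$$
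By the decay of $\tilde\phi$, the other pairs $(r,z)$ contribute at most $C\|f^Q\|_1(\rho+\|z-z_Q\|)^{-n-3}$ to $Sf^Q(z)$. Integration proves (6.3).

### 6.2 A weak type estimate

Define
$$\mathcal Nf(z)=\sup_{s>0}\frac{|U_f(X(s,z))-f(z)|}s.$$

**Lemma 9.** *For $f\in C_c^\infty$ and $\tau>0$, we have $\tau\,|\{\mathcal Nf>\tau\}|\lesssim\|Sf\|_1+\|f^\sharp\|_1$.*

*Proof.* **An extension of $f$.** Put
$$f_r=R_r^{*2k}f,\qquad\eta_r=rH^*f_r=R_r^{*k}T_r^*f,\qquad\vartheta_r=\partial_rf_r=-4kR_r^*\eta_r.$$
By (2.1) and (2.3), $\langle\eta\rangle_\infty+[\![\vartheta]\!]\lesssim b_f$. Since $T_r^*1=0$, we also have $\sup_r\|\eta_r\|_1\lesssim\|f^\sharp\|_1$.

Choose a smooth $\Theta$, equal to $1$ on $(-\infty,N]$ and to $0$ on $[5N,\infty)$, such that
$$\Theta'\in C_c^\infty(N,5N),\qquad\int y\,\Theta'(y)\,dy=0.$$
With $w$ as in Section 3, define
$$\mathcal E_\varepsilon=-\int_\varepsilon^{1/\varepsilon}\vartheta_r\,\Theta(w/r)\,dr,\qquad\mathcal E=\int_0^\infty f_r\,\partial_r[\Theta(w/r)]\,dr.$$
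Near $\partial\Omega$, $\mathcal E_\varepsilon$ equals $f_\varepsilon-f_{1/\varepsilon}$, which tends to $f$ uniformly as $\varepsilon\to0$. Integration by parts shows that $\mathcal E_\varepsilon\to\mathcal E$ locally uniformly in $\Omega$.

The weight $\partial_r[\Theta(w/r)]$ has integral $1$, is supported where $r\approx\delta$, and is $O(1/\delta)$. So (2.3) gives
$$|\mathcal E-f(z)|\lesssim s\,(f^\sharp+Mf^\sharp)(z)\quad\text{on }\mathcal C(X(s,z)).\tag{6.4}$$

**The dual solution.** Let $c$ be a small constant, and let $E$ be a compact subset of $\{\mathcal Nf>\tau,\ f^\sharp+Mf^\sharp\le c\tau\}$. By the weak type of $M$, it suffices to estimate $|E|$.

The Vitali lemma gives finitely many disjoint cubes $Q_j=Q(z_j,s_j)$ with $z_j\in E$, such that
$$|E|\lesssim\sum|Q_j|,\qquad|U_f(X(s_j,z_j))-f(z_j)|>\tau s_j.$$
Let $\mathcal C_j=\mathcal C(X(s_j,z_j))$. For small $c$, local boundedness and (6.4) give $\operatorname{avg}_{\mathcal C_j}|U_f-\mathcal E|\gtrsim\tau s_j$. Set
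$$m=\sum_js_j^{-2}1_{\mathcal C_j}\operatorname{sgn}(U_f-\mathcal E),\qquad u(Y)=\int G(Y,X)\,m(X)\,dX.$$
Then $\tau|E|\lesssim\int(U_f-\mathcal E)\,m$.

The Green potential of $s_j^{-2}1_{\mathcal C_j}$ is uniformly bounded, and $\omega^Y(Q_j)\gtrsim1$ on $\mathcal C_j$ by (B2). The maximum principle therefore gives
$$|u(Y)|\lesssim\sum_j\omega^Y(Q_j)\le1.$$
Thus a fixed multiple of $u$ satisfies (3.4). By Proposition 5, its function $a$ is Carleson.

Since $A$ is smooth, $L^*\mathcal E_\varepsilon$ is bounded. It is supported in a strip and decays exponentially in $z$. Green's representation gives
$$\int(U_f-\mathcal E)\,m=-\lim_{\varepsilon\to0}\int_\Omega u\,L^*\mathcal E_\varepsilon.$$

**The pairing.** By the product rule,
$$L^*\big(\vartheta\,\Theta(w/r)\big)=\Theta H^*\vartheta-r^{-1}\Theta'\,\Gamma(w,\vartheta)+r^{-2}\vartheta\,(F\Theta'-q\Theta'').$$
In the first term, write $H^*\vartheta=\partial_r(\eta_r/r)$ and integrate by parts in $r$. After pairing with $u$, the endpoint terms are $O(\sup_r\|\eta_r\|_1)$. Taking $V=u$ in Section 3.2, we obtain
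$$\int_\Omega uL^*\mathcal E_\varepsilon=\int_{\{\varepsilon<r<1/\varepsilon\}}\Big[rM_{\Theta'}\Gamma(w,\vartheta)-\eta\,(M_{y\Theta'}+\theta M_{\Theta'})-\vartheta\,(FM_{\Theta'}-qM_{\Theta''})\Big]d\mu+O(\|f^\sharp\|_1).$$

Both $y\Theta'$ and $\Theta''$ are derivatives of functions in $C_c^\infty(N,5N)$. So Lemma 3 gives $\langle M_{y\Theta'}\rangle_\infty+\langle M_{\Theta''}\rangle_\infty\lesssim a$. For the first term we use Lemma 4, with cutoffs increasing to $1$. Together with (3.1) and (3.2), this bounds the integral by $C\int(a+b)\,b_f\,d\mu$. Now apply (6.2). ∎

### 6.3 Proof of (a)⇒(d\*)

We use the good-$\lambda$ method of [Sh, AM]. Let $p_0>1$ be a reverse Hölder exponent given by (c). Choose $f^\sharp$ as in (6.1), and put
$$\mathcal Mh=(M|h|^{1/2})^2,\qquad\mathcal G=M(Sf+Mf^\sharp).$$
Fix $Q$ of radius $\rho$, and let $\Xi=\inf_Q\mathcal M\mathcal Nf+\inf_Q\mathcal G$. Lemma 9, (6.3) and Kolmogorov's inequality give
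$$\Big(\operatorname{avg}_{4Q}(\mathcal Nf^Q+f^\sharp)^{1/2}\Big)^2\lesssim\inf_Q\mathcal G.\tag{6.5}$$

The solution $U=U_f-U_{f^Q}-\operatorname{avg}_{5Q}f$ has zero boundary values on $4Q$. For $z\in4Q$ it satisfies $|U(X(s,z))|\le s(\mathcal Nf+\mathcal Nf^Q)(z)$. Extend $|U|$ by zero and apply local boundedness with exponent $1/2$. We find that $|U|\lesssim\rho\,\Xi$ on $\{z\in3Q,\ \delta<2\rho\}$.

By (B4), (B3) and the Harnack bound $\omega_Q\lesssim\omega_{2Q}$,
$$s^{-1}|U(X(s,z))|\lesssim\Xi\,|Q|\,M\big(1_{2Q}\,d\omega_{2Q}/dz\big)(z)\qquad(z\in Q,\ s<\rho).$$
For $z\in Q$ and $s\ge\rho$, interior local boundedness with exponent $1/2$ gives
$$s^{-1}|U_f(X(s,z))-f(z)|\lesssim\Xi+f^\sharp(z).$$
Consequently, on $Q$,
$$\mathcal Nf\lesssim\mathcal Nf^Q+f^\sharp+\Xi\,h_Q,\qquad\text{where }\operatorname{avg}_Qh_Q^{p_0}\lesssim1.\tag{6.6}$$

Take a Whitney decomposition of $\{\mathcal M\mathcal Nf>\tau\}$. Apply (6.5) and (6.6) to fixed dilates of its cubes, large enough to meet the complement. Since $\mathcal M$ is of weak type $(\frac12,\frac12)$ and bounded on $L^{p_0}$, we obtain, for large $K$ and $0<\varepsilon<1$,
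$$|\{\mathcal M\mathcal Nf>K\tau,\ \mathcal G\le\varepsilon\tau\}|\lesssim\big(K^{-p_0}+(\varepsilon/K)^{1/2}\big)\,|\{\mathcal M\mathcal Nf>\tau\}|.$$

Let $1<p<p_0$. Multiply by $\tau^{p-1}$ and integrate over $0<\tau<\tau_0$. These integrals are finite, because Lemma 9 with a compactly supported choice of $f^\sharp$ gives $|\{\mathcal M\mathcal Nf>\tau\}|\le C_f/\tau$. Choose $K$ large and then $\varepsilon$ small, absorb, and let $\tau_0\to\infty$. This yields
$$\|\mathcal Nf\|_p\lesssim\|\mathcal G\|_p\lesssim\|f\|_{1,p}.$$
Finally, Caccioppoli's inequality and local boundedness give $\widetilde N(\nabla U_f)\lesssim M(\mathcal Nf+f^\sharp)$ a.e. This proves (d\*) for all $1<p<p_0$. ∎

### 6.4 Proof of (d\*)⇒(c)

This implication is known [DD]; we give the short proof under (1.1) alone.

Fix $Q$ of radius $\rho$, and let $z^+=z_Q+(0,100\rho^2)$. Take a standard bump function $f\ge0$, equal to $1$ on $Q(z^+,\rho)$ and supported in $Q(z^+,2\rho)$. By (B2), $U_f\gtrsim1$ on $\mathcal C(P_Q)$. The maximum principle then gives $U_f\gtrsim\rho^{n+1}G_Q$ outside that cylinder.

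Since $f=0$ on $Q$, local boundedness for $\partial_\lambda U_f$ and (B3) give
$$\rho^{n+1}\frac{\omega_Q(Q(z,s))}{|Q(z,s)|}\lesssim\frac{U_f(X(s,z))}s\lesssim\widetilde N(\nabla U_f)(z)\qquad(z\in Q,\ s<\rho).$$
By (d\*), the right side has $L^p$ norm at most $C\rho^{-1}|Q|^{1/p}$. Letting $s\to0$ shows that $\omega_Q$ is absolutely continuous on $Q$ and satisfies the reverse Hölder estimate with exponent $p$. This is (c), and the proof of Theorem 1 is complete. ∎

## References

[AEN] P. Auscher, M. Egert, K. Nyström, *$L^2$ well-posedness of boundary value problems for parabolic systems with measurable coefficients*, J. Eur. Math. Soc. 22 (2020).

[AEN2] P. Auscher, M. Egert, K. Nyström, *The Dirichlet problem for second order parabolic operators in divergence form*, J. Éc. polytech. Math. 5 (2018).

[AM] P. Auscher, J. M. Martell, *Weighted norm inequalities, off-diagonal estimates and elliptic operators, Part I*, Adv. Math. 212 (2007).

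[Ar] D. G. Aronson, *Bounds for the fundamental solution of a parabolic equation*, Bull. Amer. Math. Soc. 73 (1967).

[BFHH] S. Bortz, S. Ferris, P. Hidalgo-Palencia, S. Hofmann, *A variable coefficient free boundary problem for $L^p$-solvability of parabolic Dirichlet problems in graph domains*, arXiv:2503.00873.

[BHMN] S. Bortz, S. Hofmann, J. M. Martell, K. Nyström, *Solvability of the $L^p$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph*, arXiv:2306.17291.

[CF] R. Coifman, C. Fefferman, *Weighted norm inequalities for maximal functions and singular integrals*, Studia Math. 51 (1974).

[CMS] R. Coifman, Y. Meyer, E. M. Stein, *Some new function spaces and their applications to harmonic analysis*, J. Funct. Anal. 62 (1985).

[D] M. Dindoš, *The Regularity datum on time-varying graph domains and Dirichlet–Regularity duality*, arXiv:2609.18874.

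[DD] M. Dindoš, L. Dyer, *Parabolic regularity and Dirichlet boundary value problems*, Nonlinear Anal. (2019).

[DDH] M. Dindoš, L. Dyer, S. Hwang, *Parabolic $L^p$ Dirichlet boundary value problem and VMO-type time-varying domains*, Anal. PDE 13 (2020).

[DPP] M. Dindoš, S. Petermichl, J. Pipher, *BMO solvability and the $A_\infty$ condition for second order parabolic operators*, Ann. Inst. H. Poincaré C 34 (2017).

[DPU] M. Dindoš, J. Pipher, M. Ulmer, *The $L^p$ regularity problem for parabolic operators with transversally independent coefficients*, arXiv:2509.06627.

[FSY] E. Fabes, M. Safonov, Y. Yuan, *Behavior near the boundary of positive solutions of second order parabolic equations II*, Trans. Amer. Math. Soc. 351 (1999).

[HKMP1] S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, *Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators*, J. Amer. Math. Soc. 28 (2015).

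[HKMP2] S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, *The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients*, Math. Ann. 361 (2015).

[HL1] S. Hofmann, J. Lewis, *$L^2$ solvability and representation by caloric layer potentials in time-varying domains*, Ann. of Math. 144 (1996).

[HL2] S. Hofmann, J. Lewis, *The $L^p$ regularity problem for the heat equation in non-cylindrical domains*, Illinois J. Math. 43 (1999).

[HL3] S. Hofmann, J. Lewis, *The Dirichlet problem for parabolic operators with singular drift terms*, Mem. Amer. Math. Soc. 151 (2001).

[HLN] S. Hofmann, J. Lewis, K. Nyström, *Caloric measure in parabolic flat domains*, Duke Math. J. 122 (2004).

[KKPT] C. Kenig, B. Kirchheim, J. Pipher, T. Toro, *Square functions and the $A_\infty$ property of elliptic measures*, J. Geom. Anal. 26 (2016).

[KW] R. Kaufman, J.-M. Wu, *Parabolic measure on domains of class Lip $1/2$*, Compositio Math. 65 (1988).

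[LM] J. Lewis, M. Murray, *The method of layer potentials for the heat equation in time-varying domains*, Mem. Amer. Math. Soc. 114 (1995).

[Mc] A. McIntosh, *Operators which have an $H_\infty$ functional calculus*, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986).

[Mo] M. Mourgoglou, *On the $L^p$-Neumann problem for divergence form elliptic equations in the upper half-space*, arXiv:2611.24808.

[N1] K. Nyström, *The Dirichlet problem for second order parabolic operators*, Indiana Univ. Math. J. 46 (1997).

[N2] K. Nyström, *Boundary value problems and duality between $L^p$ Dirichlet and regularity problems for second order parabolic systems in non-cylindrical domains*, Collect. Math. 57 (2006).

[N3] K. Nyström, *A counterexample to the global $L^2$ Dirichlet estimate for parabolic equations with symmetric coefficients*, arXiv:2612.14813.

[RN] J. Rivera-Noriega, *Absolute continuity of parabolic measure and area integral estimates in non-cylindrical domains*, Indiana Univ. Math. J. 52 (2003).

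[Ru] E. Russ, *The atomic decomposition for tent spaces on spaces of homogeneous type*, Proc. Centre Math. Appl. Austral. Nat. Univ. 42 (2007).

[Sh] Z. Shen, *The $L^p$ boundary value problems on Lipschitz domains*, Adv. Math. 216 (2007).

[St] R. Strichartz, *Bounded mean oscillation and Sobolev spaces*, Indiana Univ. Math. J. 29 (1980).
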